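\documentclass[11pt]{amsart}
\usepackage{amssymb,amsthm}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}
\newcommand{\A}{\mathcal A}
\newcommand{\dbar}{\bar\partial}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\ext}{{\textstyle\bigwedge}}

\begin{document}
\title{Quotients of Hilbert Modules without Symmetry}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be the Bergman module of a smoothly bounded domain in $\C^d$ that is
strongly pseudoconvex, or convex of finite type. We show that the
self-commutators of every submodule of $G\otimes\C^r$ generated by
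polynomials are dominated by constant multiples of the ambient ones. Hence
$p$-essential normality passes to the submodule and its quotient, with no
loss in $p$. The same holds for suitably weighted Bergman modules of an
arbitrary bounded convex domain. In the strongly pseudoconvex case the
self-commutators of the quotient have singular values $O(n^{-1/\kappa})$,
$\kappa$ being the dimension of its support. For inhomogeneous relations this
is new even on the ball.

Arveson asked whether $p$-essential normality always passes from a standard
Hilbert module to its linearized quotients. These results give a positive
answer for a large class of modules. We also show that in general the answer
is no.
\end{abstract}
\maketitle

\section{Introduction}\label{S:in}

Commuting operators that satisfy prescribed polynomial relations can be
produced in the following way. One starts with the coordinate multiplications
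$Z_1,\dots,Z_d$ on a Hilbert space $G$ of holomorphic functions, a
finite-dimensional Hilbert space $E$, and a submodule $M\subseteq\A\otimes E$,
where $\A=\C[z_1,\dots,z_d]$. One then divides $S=G\otimes E$ by the closed
submodule $[M]$ spanned by the products $gp$, $g\in G$, $p\in M$. We write $P$
for the projection on $[M]$, $A_j$ for the restriction of $Z_j$ to $[M]$, and
$B_j$ for its compression to $[M]^\perp\cong S/[M]$. A module is
\emph{$p$-essentially normal} when all commutators $[Z_j^*,Z_k]$ of its
coordinate operators lie in the Schatten class $\mathcal L^p$, with
$\mathcal L^\infty$ the compact operators. The question is whether $[M]$ and
$S/[M]$ inherit this property from $G$.

The main theorem of Arveson's paper \cite[Theorem 8.1]{arvQ} treats graded
submodules of a \emph{standard} Hilbert module. Here $G$ is a \emph{graded
completion}: it is a completion of $\A$ in which homogeneous polynomials of
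different degrees are orthogonal, the $Z_j$ are bounded, and
$Z_1G+\dots+Z_dG$ is closed. The theorem reduces essential normality of the
quotient to the case of linear relations. Two questions were left open in
\cite[\S10]{arvQ}. Conjecture A asserts essential normality in the linear case
when $G$ is essentially normal and invariant under the full unitary group.
Problem B asks whether $p$-essential normality is inherited in the linear case
for \emph{every} graded completion.

The unitarily invariant case has recently been settled. Bruce and Dor-On
\cite{BD} and Ding, Fang and Tang \cite{DFT1} proved that graded quotients of
the $d$-shift module $H^2\otimes E$ have self-commutators with singular values
$O(n^{-1/\kappa})$. Here $\kappa\ge1$ is the dimension of the zero set $V$ of
the annihilator of $(\A\otimes E)/M$. This establishes Arveson's conjecture in
the sharp form proposed by Douglas \cite{Dou}. Ding, Fang and Tang
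\cite{DFT2} then treated ungraded $M$, for $H^2$ and the weighted Bergman
modules of the ball. They obtained membership in $\mathcal L^p$ for
$p>\kappa$, and left the endpoint open apart from one family of ideals.

All of this concerns the Euclidean ball. To see what remains, let $G$ be the
Bergman module of the domain
$$
|x|^4+|y|^4+|z|^4<1
$$
in $\C^3$, and impose the relation $x^2=y^2z$. The boundary has weakly
pseudoconvex points, and the surface is singular along a line that runs into
them. We know of no earlier theorem that decides whether this quotient is
essentially normal.

Our main result is the operator inequality
\begin{equation}\label{inEq1}
P[Z_j^*,Z_j]P\ \le\ [A_j^*,A_j]\ \le\ C\cdot P[Z_j^*,Z_j]P,\qquad 1\le j\le d
\end{equation}
(Theorem \ref{doThm1}). It holds for all $M$, graded or not, in the Bergman
modules of strongly pseudoconvex domains, convex domains of finite type and
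complex ellipsoids, and in certain weighted Bergman modules of every bounded
convex domain. The constant depends on $M$ only through its Hilbert function.
It follows that \emph{for these modules, $p$-essential normality passes to
every polynomial submodule and quotient}. No symmetry of the domain is needed,
and the variety may be singular, nonreduced or tangent to the boundary. In
Section \ref{S:sv} we prove the endpoint estimate $O(n^{-1/\kappa})$ for the
Bergman module of every smoothly bounded strongly pseudoconvex domain. In
Section \ref{S:fa} we show that some hypothesis on $G$ is indispensable:
\emph{Problem B has a negative answer in every dimension $d\ge2$}.

The proof begins with a stronger linearization, in which all higher relations
become linear, uniformly over a compact family of modules. This gives local
division with bounds that survive every affine change of variables. An
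integral formula then assembles the local information. Compact families with a
fixed Hilbert function are used in both \cite{BD} and \cite{DFT1}. Our local
division theorem is a variant of \cite[Theorem C]{DFT1}, and we claim no
priority for it. That paper also combines local division with partitions of
unity. Its global step is an $L^2$ estimate for $\dbar$ in large homogeneous
degree, whereas ours uses the weighted formulas of Berndtsson and Andersson
\cite{BA,And} and needs no grading. Other earlier work is discussed in Section
\ref{S:cp}.

We write $a\lesssim b$ for $a\le Cb$, and $a\asymp b$ when also
$b\lesssim a$. We use freely the flatness of the ring $\mathcal O_x$ of germs
over $\A$, Cartan's Theorem B, and the fact that submodules of
$\mathcal O_x\otimes E$ are closed under locally uniform limits. A holomorphic
function is \emph{locally in $M$} on a set if its germ at each point $x$ of
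that set lies in $\mathcal O_xM$. Every element of $[M]$ is locally in $M$.

\section{Admissible Domains}\label{S:ad}

Let $\Omega\subseteq\C^d$ be a bounded domain with boundary distance $\delta$,
and let $w$ be a positive continuous integrable function on $\Omega$. The
module $G$ consists of the holomorphic functions in $L^2(w)$. We write
$\|\cdot\|$ for the norm of $L^2(w)$, for scalar or $E$-valued functions.

Suppose given a norm $|\cdot|_\zeta$ on $\C^d$ that depends continuously on
$\zeta\in\Omega$. Let $D_\zeta$ be its open unit ball, and put
$$
v(\zeta)=\operatorname{vol}D_\zeta,\qquad
r_j(\zeta)=\sup_{y\in D_\zeta}|y_j|,\qquad
\nu=\nu(z,\zeta)=1+|z-\zeta|_\zeta,
$$
$$
K_N\phi(z)=\int_\Omega\nu(z,\zeta)^{-N}\phi(\zeta)\,\frac{d\zeta}{v(\zeta)}.
$$
Differential forms are always forms in $\zeta$, with $z$ as a parameter. The
size $|\alpha|_\zeta$ of a form at $\zeta$ is the supremum of its values on
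vectors from $D_\zeta$. We write $\iota$ for contraction with the vector field
$\sum_j(\zeta_j-z_j)\partial/\partial\zeta_j$.

\begin{defn}\label{adDef1}
The pair $(\Omega,w)$ is \emph{admissible} if the norms can be chosen so that:
\begin{enumerate}
\item[(A1)] $\zeta+D_\zeta\subseteq\Omega$, and $|z-\zeta|_\zeta\le1/2$
implies $|\cdot|_z\asymp|\cdot|_\zeta$ and $w(z)\asymp w(\zeta)$.
\item[(A2)] There is a $(1,0)$-form $Q=\sum_jQ_j(\zeta,z)\,d\zeta_j$, smooth
on $\Omega\times\Omega$ and holomorphic in $z$, such that
$\gamma=1-\iota Q$ satisfies $|\gamma|\lesssim\nu^{-1}$, and
$|\dbar Q|_\zeta\lesssim\nu^2$.
\item[(A3)] $K_N$ is bounded on $L^2(w)$ for some $N$.
\end{enumerate}
\end{defn}

On a convex domain we always take
$$
D_\zeta=\{y\in\C^d:\zeta+\lambda y\in\Omega\text{ for all }
\lambda\in\C,\ |\lambda|\le1\}.
$$
We call a convex domain \emph{tame} if, for some $C$,
\begin{equation}\label{adEq1}
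\dist(\zeta+\lambda y,\Omega)\le C\lambda^C\delta(\zeta),\qquad
\zeta\in\Omega,\quad y\in D_\zeta,\quad\lambda\ge1 .
\end{equation}
The following is proved in Appendix \ref{S:ex}.

\begin{thm}\label{adThm1}
The pair $(\Omega,w)$ is admissible in each of these cases.
\begin{enumerate}
\item[(a)] $\Omega$ is strongly pseudoconvex with smooth boundary, and
$w=\delta^s$, $s>-1$.
\item[(b)] $\Omega$ is a tame convex domain, and $w=\delta^s$, $s>-1$.
\item[(c)] $\Omega$ is any bounded convex domain, and $w=v^s$, $s>d-1$.
\end{enumerate}
Smoothly bounded convex domains of finite type are tame, as are the ellipsoids
$\sum_j|z_j|^{q_j}<1$ with real exponents $q_j\ge1$.
\end{thm}

\begin{rem}[Cells and partitions of unity]\label{adRem1}
By (A1) the norms form a slowly varying metric. So for each small
$\epsilon>0$ there are a discrete set $X\subseteq\Omega$ and a smooth
partition of unity $(\chi_a)_{a\in X}$ with
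$\supp\chi_a\subseteq a+\epsilon D_a$ and $|d\chi_a|_\zeta\lesssim1$, such
that the sets $a+\frac12D_a$ are locally finite and have bounded overlap
\cite[\S1.4]{Hor}.

Fix $\epsilon_*>0$ so small that the cells
$\Delta_\zeta=\zeta+\epsilon_*D_\zeta$ satisfy
$\Delta_\zeta\subseteq a+\frac14D_a$ whenever $\zeta\in\Delta_a$. For
holomorphic $f$ put $f^\sharp(\zeta)=\sup_{\Delta_\zeta}|f|$. By (A1) and
Fubini's theorem, every $\phi\ge0$ satisfies
\begin{equation}\label{adEq2}
\int_\Omega\Big(\int_{\zeta+\frac12D_\zeta}\phi\Big)
\frac{w(\zeta)}{v(\zeta)}\,d\zeta\lesssim\int_\Omega\phi\,w .
\end{equation}
Since $r_j$ is essentially constant on $\zeta+\frac12D_\zeta$, the mean value
inequality now gives $\|f^\sharp\|\lesssim\|f\|$ and
$\|r_jf^\sharp\|\lesssim\|r_jf\|$.
\end{rem}

\section{Uniform Linearization}\label{S:ul}

Let $\mathcal P_n$ be the space of polynomials of degree at most $n$. The
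\emph{Hilbert function} of $M$ is $h(n)=\dim(M\cap(\mathcal P_n\otimes E))$.
It is unchanged by affine substitutions. To obtain a compact parameter space
we allow more general filtrations. Let $\mathcal X_h$ be the set of sequences
$F=(F_n)_{n\ge0}$ of subspaces with
$$
F_n\subseteq\mathcal P_n\otimes E,\qquad \dim F_n=h(n),\qquad
\mathcal P_1F_n\subseteq F_{n+1}.
$$
This is a closed subset of a product of Grassmannians, hence compact, and the
affine group acts on it. Put $F_n=0$ for $n<0$. The union
$F_\infty=\bigcup_nF_n$ is a submodule of $\A\otimes E$. We identify $M$ with
its own filtration by degree.

Let $\ext^k$ be the space of constant $(k,0)$-forms. Regarding elements of
$F_n$ as polynomials in $z$, set
$C^m_k=\C[\zeta]\otimes F_{m-k}\otimes\ext^k$. Contraction defines maps
$\iota_k:C^m_k\to C^m_{k-1}$ for $k\ge1$, and we let $\iota_0$ be the
substitution $z=\zeta$. This gives a complex of finitely generated free
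$\C[\zeta]$-modules
\begin{equation}\label{ulEq1}
0\longrightarrow C^m_d\xrightarrow{\ \iota_d\ }\cdots
\xrightarrow{\ \iota_1\ }C^m_0\xrightarrow{\ \iota_0\ }\C[\zeta]\otimes E,
\end{equation}
in which $\iota_1,\dots,\iota_d$ are matrices of polynomials of degree at most
one. That high truncations of a graded module have linear resolutions is due
to Eisenbud and Goto \cite{EG}. We need this explicit form of their result,
with a uniform truncation.

\begin{thm}[Uniform linearization]\label{ulThm1}
There is an $m_0$, depending only on $d$, $\dim E$ and $h$, such that for all
$m\ge m_0$ and $F\in\mathcal X_h$ the complex \eqref{ulEq1} is exact and the
range of $\iota_0$ is $F_\infty$.
\end{thm}

\begin{proof}
The union of the complexes $C^n$, $n\ge0$, is the Koszul complex of
$\zeta_1-z_1,\dots,\zeta_d-z_d$ on $F_\infty[\zeta]$. Taking $\zeta-z$ as a new
variable shows that this is a resolution of $F_\infty$. So it suffices to
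prove that $C^n/C^{n-1}$ is acyclic for $n>m_0$.

Homogenizing $F_n$ to degree $n$ with a variable $z_0$ gives a graded
submodule $Y\subseteq\C[z_0,\dots,z_d]\otimes E$ with $\dim Y_n=h(n)$, and
$Y/z_0Y=\bigoplus_nF_n/F_{n-1}$. The $\zeta$-part of $\iota$ vanishes on
$C^n/C^{n-1}$. Hence, up to sign, this quotient is $\C[\zeta]$ tensored with
the degree $n$ part of the Koszul complex of $z_1,\dots,z_d$ on $Y/z_0Y$.
Since $z_0$ is injective on $Y$, that Koszul complex has the same homology as
the one of $z_0,\dots,z_d$ on $Y$. We must therefore bound the degrees in
which $Y$ has Koszul homology.

Give the variables and a basis of $E$ rationally independent weights, and let
the corresponding one-parameter group of diagonal substitutions act on $Y$. In
each degree the orbit converges to a space spanned by monomials. The limit is
a monomial submodule $Y'$ with $\dim Y'_n=h(n)$. The dimension of the Koszul
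homology in a given degree is constant along the orbit, and cannot drop in the
limit. Each $Y'$ has Koszul homology in only finitely many degrees. So it is
enough to see that only finitely many $Y'$ are possible, a fact contained in
\cite{Mac}.

If there were infinitely many, a diagonal argument would give a sequence of
distinct ones that stabilizes in each degree. Its limit is a finitely
generated submodule, and so is contained in all late terms. Having the same
dimensions, it equals all of them, which is absurd.
\end{proof}

\section{Division with Bounds}\label{S:db}

We begin with a classical form of the Grauert--Hironaka division theorem; see
\cite{Doua,HM}. The proof is short enough to include. For a polyradius
$\varrho$, let $\mathcal B_\varrho$ be the Banach algebra of power series with
$\sum|y_\alpha|\varrho^\alpha<\infty$.

\begin{prop}\label{dbProp1}
Given finitely many polynomial matrices, there are arbitrarily small polyradii
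$\varrho$ such that each of these matrices $\Psi$ has the following property.
If $y$ is a vector over $\mathcal B_\varrho$ and $y=\Psi x$ is solvable in
germs at $0$, then it has a solution over $\mathcal B_\varrho$ with
$\|x\|\le C\|y\|$, where $C$ is independent of $y$.
\end{prop}

\begin{proof}
Choose rationally independent positive numbers $\omega_j,c_i$, and give the
vector monomial $\zeta^\alpha e_i$ the weight $\omega\cdot\alpha+c_i$. Take
$\varrho_j=t^{\omega_j}$ with $0<t<1$, and use the $\ell^1$ norm in which a
vector monomial of weight $c$ has norm $t^c$. The \emph{initial monomial} of a
nonzero germ is its monomial of least weight.

By Dickson's lemma there are finitely many germs $y_l=\Psi x_l$, with initial
terms $\mu_l$, such that the initial monomial of every nonzero germ in the
range of $\Psi$ is a multiple of some $\mu_l$. For all small $t$, the $x_l$
have entries in $\mathcal B_\varrho$ and $\|y_l-\mu_l\|\le\frac12\|\mu_l\|$.

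Sorting the terms of $y$, write $y=\sum g_l\mu_l+y'$, where no term of $y'$ is
a multiple of any $\mu_l$ and $\sum\|g_l\|\|\mu_l\|+\|y'\|=\|y\|$. Replacing
$\mu_l$ by $y_l$ leaves an error of norm at most $\frac12\|y\|$. Iterating
gives $y=\sum\tilde g_ly_l+y''$, with
$\sum\|\tilde g_l\|\|\mu_l\|\le2\|y\|$ and no term of $y''$ a multiple of any
$\mu_l$. The germ of $y''$ is in the range of $\Psi$, so $y''=0$. Take
$x=\sum\tilde g_lx_l$.
\end{proof}

Fix $m\ge m_0$, a point $a\in\C^d$, and the open unit ball $D$ of any norm. A
\emph{$k$-chain} on $a+D$ is a holomorphic function $u$ of $\zeta\in a+D$ with
values in $F_{m-k}\otimes\ext^k$. Put
$$
\|u\|_{a,D}=\sup\{|u(\zeta,z)(y_1,\dots,y_k)|:\ \zeta,z\in a+D,\ y_i\in D\}.
$$
For $E$-valued functions, $\|\cdot\|_{a,D}$ is the supremum norm on $a+D$.

\begin{thm}\label{dbThm1}
There are constants $\theta\in(0,1)$ and $C$, depending only on $d$, $\dim E$,
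$h$ and $m$, with the following property for all $F\in\mathcal X_h$, $a$ and
$D$. Suppose that either
\begin{enumerate}
\item[(i)] $k=0$ and $y:a+D\to E$ is holomorphic and locally in $F_\infty$, or
\item[(ii)] $1\le k\le d$ and $y$ is a $(k-1)$-chain on $a+D$ with
$\iota_{k-1}y=0$.
\end{enumerate}
Then $y=\iota_ku$ for a $k$-chain $u$ on $a+\theta D$ with
$\|u\|_{a,\theta D}\le C\|y\|_{a,D}$.
\end{thm}

\begin{proof}
The statement is invariant under affine substitutions made simultaneously in
$\zeta$ and $z$. By Auerbach's lemma we may assume that $a=0$ and
$\mathbb D^d\subseteq D\subseteq d\,\mathbb D^d$, where $\mathbb D$ is the unit
disk. By Theorem \ref{ulThm1}, flatness and Theorem B, we have $y=\iota_kx$
for some $k$-chain $x$ on $D$. Only the estimate is in question. Since
$\mathcal X_h$ is compact, it suffices to prove it for $F$ near a fixed $F^0$.

For $n\le m$, identify $F_n$ with $F^0_n$ by an isomorphism close to the
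identity. The $\iota_k$ become matrices of polynomials of bounded degree,
which converge to the matrices $\iota^0_k$ of $F^0$ as $F\to F^0$. Apply
Proposition \ref{dbProp1} to the $\iota^0_k$, with all $\varrho_j<1/2$, and
use the norms of $\mathcal B_\varrho$. The entries of $x$ lie in
$\mathcal B_\varrho$, and $\|y\|\lesssim\|y\|_{0,D}$.

There is an $x_1$ with $\iota^0_kx_1=\iota^0_kx$ and
$\|x_1\|\le C_1\|\iota^0_kx\|$. By exactness for $F^0$, there is an $x_2$ with
$x-x_1=\iota^0_{k+1}x_2$ and $\|x_2\|\lesssim\|x\|$; here $\iota_{d+1}=0$.
Suppose that $\|\iota_l-\iota^0_l\|\le\eta$ for all $l$. Then
$x'=x-\iota_{k+1}x_2$ satisfies $\iota_kx'=y$ and
$$
\|x'\|\le\|x_1\|+\eta\|x_2\|\le C_1\|y\|+C_2\eta\|x\|,
$$
with $C_1,C_2$ depending only on $F^0$. If $C_2\eta\le1/2$, repeating this
step produces a solution $u$ with $\|u\|\le3C_1\|y\|$. Finally, the norm of
$\mathcal B_\varrho$ dominates the supremum norm on $\theta D$ for small
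$\theta$.
\end{proof}

\section{An Integral Formula}\label{S:if}

Throughout this section and the next, $(\Omega,w)$ is admissible, $K_N$ is
bounded, and $m$ is large enough for both $M$ and $\A\otimes E$. Constants
depend only on $(\Omega,w)$, $N$, $\dim E$ and the Hilbert function of $M$.
Following Andersson \cite{And}, put $\nabla=\iota-\dbar$. This is an
antiderivation with $\nabla^2=0$.

\begin{prop}\label{ifProp1}
For every $f\in S$ there is a smooth form $U=U_0+\dots+U_d$, where $U_k$ has
bidegree $(k,k)$ and its coefficients lie in $\mathcal P_m\otimes E$ as
functions of $z$, such that
$$
\nabla U=0,\qquad U_0(z,z)=f(z),\qquad
|U(\zeta,z)|_\zeta\lesssim\nu^mf^\sharp(\zeta).
$$
If $f$ is locally in $M$ on $\Delta_\zeta$, then the coefficients of
$U(\zeta,\cdot)$ belong to $M$.
\end{prop}

\begin{proof}
Choose $\epsilon_*>\epsilon_{-1}>\epsilon_0>\dots>\epsilon_d>\epsilon$, each
sufficiently small relative to its predecessor, and take the partition of
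unity of Remark \ref{adRem1}. Call a tuple $(a_0,\dots,a_k)$ from $X$, with
$k\le d$, a \emph{simplex} if the supports of the $\chi_{a_i}$ have a common
point $\zeta$. By (A1) we can arrange that for every simplex and every such
$\zeta$,
$$
a_i+\epsilon_{-1}D_{a_i}\subseteq\Delta_\zeta,\qquad
a_0+\theta^{-1}\epsilon_kD_{a_0}\subseteq a_i+\epsilon_{k-1}D_{a_i},
\qquad0\le i\le k .
$$
Call a simplex \emph{good} if $f$ is locally in $M$ on each
$a_i+\epsilon_{-1}D_{a_i}$. Faces of good simplices are good.

By induction on $k$, Theorem \ref{dbThm1} provides $k$-chains
$u_{a_0\dots a_k}$ on $a_0+\epsilon_kD_{a_0}$ such that
$$
\iota_0u_{a}=f,\qquad
\iota_ku_{a_0\dots a_k}=\sum_{i=0}^k(-1)^iu_{a_0\dots\hat a_i\dots a_k}
\quad(k\ge1).
$$
Indeed, the alternating sum is annihilated by $\iota_{k-1}$, by the previous
step. We apply the theorem to $M$ when the simplex is good, and to
$\A\otimes E$ otherwise. The norms of these chains are
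$\lesssim f^\sharp(\zeta)$ for $\zeta$ in the common support. As they are
polynomials of degree at most $m$ in $z$, we get
$|u_{a_0\dots a_k}(\zeta,z)|_\zeta\lesssim\nu^mf^\sharp(\zeta)$ for all $z$.
Now set
$$
U_k=(-1)^{k(k+1)/2}\sum\chi_{a_0}\,\dbar\chi_{a_1}\wedge\dots\wedge
\dbar\chi_{a_k}\wedge u_{a_0\dots a_k}.
$$
In $\iota U_k$, the faces with $i\ge1$ contribute nothing because
$\sum_a\dbar\chi_a=0$. The face $i=0$ contributes $\dbar U_{k-1}$ because
$\sum_a\chi_a=1$. Also $\dbar U_d=0$ for reasons of degree. So $\nabla U=0$,
and the other assertions are immediate.
\end{proof}

\begin{thm}\label{ifThm1}
For every $f\in S$ there is a continuous function
$\Theta:\Omega\times\Omega\to E$ such that:
\begin{enumerate}
\item[(i)] $|\Theta(\zeta,z)|\lesssim\nu^{-N-1}f^\sharp(\zeta)/v(\zeta)$.
\item[(ii)] $f(z)=\int_\Omega\Theta(\zeta,z)\,d\zeta$ for almost every $z$.
\item[(iii)] If $\phi$ is bounded and measurable, and $f$ is locally in $M$ on
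$\Delta_\zeta$ whenever $\phi(\zeta)\ne0$, then
$\int_\Omega\phi(\zeta)\Theta(\zeta,\cdot)\,d\zeta$ belongs to $[M]$.
\end{enumerate}
\end{thm}

\begin{proof}
Let $n=N+1+m+3d$, and consider
\begin{equation}\label{ifEq1}
\Xi=(1-\nabla Q)^n\wedge U=(\gamma+\dbar Q)^n\wedge U .
\end{equation}
Then $\nabla\Xi=0$, and the $(0,0)$ component of $\Xi$ equals $f(z)$ at
$\zeta=z$. By (A2), $|\Xi|_\zeta\lesssim\nu^{-N-1}f^\sharp(\zeta)$. A top
degree form of size one at $\zeta$ has density $\lesssim1/v(\zeta)$. So (i)
holds if $\Theta$ is any constant multiple of the density of $\Xi_{d,d}$.

Fix $z$, and put
$$
b=|\zeta-z|^{-2}\sum_j(\bar\zeta_j-\bar z_j)\,d\zeta_j,\qquad
\beta=\sum_{k=1}^db\wedge(\dbar b)^{k-1}.
$$
Away from $z$ we have $\nabla\beta=1$, hence $\nabla(\beta\wedge\Xi)=\Xi$. In
top degree this reads $\Xi_{d,d}=-d(\beta\wedge\Xi)_{d,d-1}$. The last term of
$\beta$ is a constant multiple of the Bochner--Martinelli kernel, and the
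other terms are less singular. So for smooth compactly supported $\chi$ equal
to $1$ near $z$, Stokes' theorem gives
$$
\int\chi\,\Xi_{d,d}=c_df(z)+\int\dbar\chi\wedge(\beta\wedge\Xi)_{d,d-1},
$$
where $c_d\ne0$ depends only on $d$.

Let $\chi$ run through the sums of the $\chi_a$ over finite sets increasing to
$X$. Then $|\dbar\chi|_\zeta\lesssim1$, and the support of $\dbar\chi$ leaves
every compact set. Since the $D_\zeta$ are uniformly bounded, $|\beta|_\zeta$
is bounded away from $z$. The last integral therefore tends to zero whenever
$K_Nf^\sharp(z)<\infty$, which by (A3) holds almost everywhere. This proves
(ii), with $\Theta\,d\zeta=c_d^{-1}\Xi_{d,d}$.

If $\phi$ has compact support, the integral in (iii) has the form
$\sum_lg_lp_l$, where $(p_l)$ is a basis of $M\cap(\mathcal P_m\otimes E)$ and
the $g_l$ are bounded holomorphic functions. So it lies in $[M]$. The general
case follows by dominated convergence, with majorant a multiple of
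$K_Nf^\sharp\in L^2(w)$.
\end{proof}

Let $W$ be the set of $\zeta\in\Omega$ such that $\Delta_\zeta$ meets $V$.

\begin{cor}\label{ifCor1}
$[M]$ consists of all $f\in S$ that are locally in $M$ on $\Omega$. For every
$f\in S$ one has $\dist(f,[M])\lesssim\|1_Wf^\sharp\|$.
\end{cor}

\begin{proof}
For the first assertion take $\phi=1$. Every holomorphic function is locally
in $M$ off $V$, so for the second we may take $\phi=1-1_W$. The remaining
integral over $W$ is $\lesssim K_N(1_Wf^\sharp)$.
\end{proof}

\section{Domination of Self-Commutators}\label{S:do}

\begin{thm}\label{doThm1}
Let $(\Omega,w)$ be admissible and let $M$ be any submodule of $\A\otimes E$.
For $f\in[M]$ and $1\le j\le d$,
$$
\|r_jf\|^2\lesssim\langle[Z_j^*,Z_j]f,f\rangle\le
\langle[A_j^*,A_j]f,f\rangle\lesssim\|r_jf\|^2 .
$$
In particular \eqref{inEq1} holds, with a constant that depends only on
$(\Omega,w)$, $\dim E$ and the Hilbert function of $M$.
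\end{thm}

\begin{proof}
The vectors $Z_j^*f$ and $A_j^*f$ are the projections of $\bar z_jf$ onto $S$
and $[M]$. So the two middle terms are $\dist(\bar z_jf,S)^2$ and
$\dist(\bar z_jf,[M])^2$, and the second inequality is clear.

For the third, consider
\begin{equation}\label{doEq1}
e_j(z)=\int_\Omega(\bar z_j-\bar\zeta_j)\,\Theta(\zeta,z)\,d\zeta .
\end{equation}
Theorem \ref{ifThm1}, with $\phi=\bar\zeta_j$, shows that
$\bar z_jf-e_j\in[M]$. Since $|z_j-\zeta_j|\le r_j(\zeta)\nu$, we have
$|e_j|\lesssim K_N(r_jf^\sharp)$. Hence
$\dist(\bar z_jf,[M])\le\|e_j\|\lesssim\|r_jf\|$.

For the first, let $g\in S$. The circular symmetry of $D_\zeta$ gives
$$
\int_{\frac12D_\zeta}y_j\,(\bar z_jf-g)(\zeta+y)\,dy
=f(\zeta)\int_{\frac12D_\zeta}|y_j|^2\,dy .
$$
By Auerbach's lemma the last integral is $\asymp r_j(\zeta)^2v(\zeta)$. So the
Schwarz inequality yields
$$
r_j(\zeta)^2|f(\zeta)|^2\lesssim
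\frac1{v(\zeta)}\int_{\zeta+\frac12D_\zeta}|\bar z_jf-g|^2 .
$$
Multiply by $w$, integrate, and apply \eqref{adEq2}.
\end{proof}

\begin{cor}\label{doCor1}
Let $(\Omega,w)$ be admissible and $0<p\le\infty$. If $G$ is $p$-essentially
normal, then so are $[M]$ and $S/[M]$ for every $M$, and
$[P,Z_j]\in\mathcal L^{2p}$. In cases (a) and (b) of Theorem \ref{adThm1},
all these modules are essentially normal.
\end{cor}

\begin{proof}
Put $T_j=[P,Z_j]=PZ_jP^\perp$. As in \cite[Proposition 4.2]{arvQ},
\begin{equation}\label{doEq2}
\begin{aligned}
{}[A_j^*,A_k]&=P[Z_j^*,Z_k]P+T_kT_j^*,\\
[B_j^*,B_k]&=P^\perp[Z_j^*,Z_k]P^\perp-T_j^*T_k .
\end{aligned}
\end{equation}
By \eqref{inEq1}, $T_jT_j^*\le C\cdot P[Z_j^*,Z_j]P$. Hence
$T_j\in\mathcal L^{2p}$, and the first assertion follows.

Let $H_jf$ be the component of $\bar z_jf$ orthogonal to $S$. Then
$[Z_j^*,Z_k]=H_k^*H_j$, and the theorem for $M=\A\otimes E$ gives
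$\|H_jf\|\lesssim\|r_jf\|$. So $G$ is essentially normal as soon as $r_j\to0$
at the boundary. In case (a) we have $r_j\lesssim\delta^{1/2}$ by
\eqref{exEq4}. In case (b), taking $\lambda=2\operatorname{diam}\Omega/|y|$ in
\eqref{adEq1} gives $r_j\lesssim\delta^{1/C}$.
\end{proof}

\begin{rem}[Standard Hilbert modules]
Suppose that $\Omega$ is balanced and $w$ is invariant under the circle group.
Then $G$ is the completion of $\A$ in a graded inner product. If $G$ is
essentially normal, then $\sum Z_jZ_j^*$ is a compact perturbation of the
Toeplitz operator with symbol $|z|^2$, which is Fredholm. So $G$ is a graded
completion. Corollary \ref{doCor1} thus answers Problem B affirmatively for
all such admissible pairs, and for relations of every degree. By Theorem
\ref{adThm1}(c), the unit ball of every norm on $\C^d$ carries weights to
which this applies.
\end{rem}

\section{Singular Values of Quotients}\label{S:sv}

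We write $s_n(T)$ for the $n$th singular value of $T$. If $\kappa=\dim V$ is
zero, the quotient is finite-dimensional, so we assume $\kappa\ge1$. Constants
in this section may depend on $M$.

\begin{thm}\label{svThm1}
Let $G$ be the unweighted Bergman module of a smoothly bounded strongly
pseudoconvex domain, and let $M$ be any submodule of $\A\otimes E$ with
$\kappa\ge1$. Then
$$
s_n([P,Z_j])=O(n^{-1/(2\kappa)}),\qquad s_n([B_j^*,B_k])=O(n^{-1/\kappa}).
$$
In particular, $S/[M]$ is $p$-essentially normal for every $p>\kappa$.
\end{thm}

We use the norms and the form $Q$ constructed in Appendix \ref{S:ex} from a
strictly plurisubharmonic defining function $\rho$. We replace $\delta$ by the
comparable smooth function $-\rho$, scaled so that $\delta\le1$. Let $R$ be
the Toeplitz operator on $S$ with symbol $\delta$, so that
$\|R^{1/2}g\|=\|\delta^{1/2}g\|$.

\begin{rem}[Integration by parts]
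We borrow a device of Bell \cite{Bell}. Let $L$ be a smooth $(1,0)$ vector
field on $\overline\Omega$ with $L\delta=1$ near the boundary. Let $g\in S$,
let $e\in L^2$ be smooth in $\Omega$, and let $\chi$ be Lipschitz with compact
support. Since $L\bar g=0$,
$$
\int(L\chi)\langle e,g\rangle_E
=-\int\chi\,\langle Le+(\operatorname{div}L)e,g\rangle_E .
$$
Take $\chi=(\delta-\epsilon)_+$, let $\epsilon\to0$, and note that
$|1-L\delta|\lesssim\delta$. This gives
\begin{equation}\label{svEq1}
|\langle e,g\rangle|\lesssim\int_\Omega\delta\,(|e|+|\partial e|)\,|g| .
\end{equation}
Taking $\chi=t^{-1}\min((\delta-\epsilon)_+,t)$ instead gives, for small $t$,
\begin{equation}\label{svEq2}
\Big|\frac1t\int_{\delta<t}\langle e,g\rangle_E\Big|\lesssim\|e\|_{1}\|g\|,
\end{equation}
where $\|\cdot\|_1$ is the $L^2$ Sobolev norm of order one.
\end{rem}

\begin{prop}\label{svProp1}
For $g\in[M]^\perp$ one has $\|[P,Z_j]g\|\lesssim\|R^{1/2}g\|$.
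\end{prop}

\begin{proof}
Let $f\in[M]$, and define $e_j$ by \eqref{doEq1}, with $N$ so large that $K_N$
is bounded on both $L^2(1)$ and $L^2(\delta)$. Then
$\langle PZ_jg,f\rangle=\langle g,\bar z_jf\rangle=\langle g,e_j\rangle$.

Differentiating a factor of \eqref{ifEq1} in $z$ multiplies its bound by at
most $C/\delta(\zeta)$. For $\gamma$ and $\dbar Q$ this is \eqref{exEq5}. For
$U$ it holds because $U$ is a polynomial in $z$ of bounded degree and
$D_\zeta$ contains a ball of radius $\asymp\delta(\zeta)$. Since
$r_j\lesssim\delta^{1/2}$, we obtain
$$
|\partial e_j|\lesssim K_N(\delta^{-1/2}f^\sharp).
$$
To justify differentiating under the integral, restrict it to compact sets.
The truncated integrals for $f$ and $\bar z_jf-e_j$ converge in $S$, hence
locally uniformly with their derivatives.

It follows that $\|e_j\|+\|\delta^{1/2}\partial e_j\|\lesssim\|f\|$. Now
\eqref{svEq1} gives
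$|\langle g,e_j\rangle|\lesssim\|\delta^{1/2}g\|\,\|f\|$.
\end{proof}

\begin{prop}\label{svProp2}
For $\phi\in S$ and $t>0$ one has
$\int_{\delta<t}|R^{1/2}\phi|^2\lesssim t\|\phi\|^2$.
\end{prop}

\begin{proof}
We may assume that $t$ is small. Cauchy's estimates give
$\|\delta g\|_1\lesssim\|g\|$ for $g\in S$. On a smoothly bounded strongly
pseudoconvex domain the Bergman projection is bounded in the norm
$\|\cdot\|_1$; this is due to Kohn, see \cite{BS}. Hence
$\|Rg\|_1\lesssim\|g\|$. Let $R_t$ be the Toeplitz operator with symbol
$t^{-1}1_{\{\delta<t\}}$. By \eqref{svEq2}, $\|R_tR\|\lesssim1$. The positive
operator $R^{1/2}R_tR^{1/2}$ has the same spectral radius as $R_tR$, so its
norm is $\lesssim1$.
\end{proof}

Fix a partition of unity as in Remark \ref{adRem1}, with
$\epsilon<\epsilon_*$. For $l\ge0$, let $X_l$ be the set of $a\in X$ such that
$2^{-l-1}<\delta(a)\le2^{-l}$ and $\supp\chi_a$ meets $W$.

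\begin{prop}\label{svProp3}
The set $X_l$ has $O(2^{l\kappa})$ elements.
\end{prop}

\begin{proof}
If $a\in X_l$, then $a+\frac14D_a$ meets $V$. Isolated points of $V$ account
for finitely many $a$. Let $V'$ be an irreducible component of dimension $k$,
where $1\le k\le\kappa$. Put $\omega=i\partial\dbar\rho$ and
$\eta=-i\partial\dbar\log\delta$. Then
$$
\eta^k=\delta^{-k}\omega^k+k\,\delta^{-k-1}\,
i\partial\rho\wedge\dbar\rho\wedge\omega^{k-1}.
$$
On $a+\frac12D_a$ the form $\eta$ is comparable to the constant K\"ahler form
of $|\cdot|_a$. So if $V'$ meets $a+\frac14D_a$, Lelong's lower bound for
volume shows that the integral of $\eta^k$ over $V'\cap(a+\frac12D_a)$ is
$\gtrsim1$. By bounded overlap, it suffices to prove that $\eta^k$ has
integral $O(\tau^{-k})$ over $V'\cap\{\tau/C<\delta<C\tau\}$, for each fixed
$C$.

The set $V'\cap\Omega$ has finite volume, which takes care of the first term.
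Choose a smooth increasing $\varphi$, vanishing near $0$, with
$\varphi\lesssim\tau$ and with $\varphi'\ge1$ on $[\tau/C,C\tau]$. The current
of integration over $V'$ is closed, so
$$
\int_{V'\cap\Omega}\varphi'(\delta)\,
i\partial\rho\wedge\dbar\rho\wedge\omega^{k-1}
=\int_{V'\cap\Omega}\varphi(\delta)\,\omega^k\lesssim\tau .
$$
This takes care of the second.
\end{proof}

\begin{proof}[Proof of Theorem \ref{svThm1}]
By Proposition \ref{svProp1} and the bound $\|H_jg\|\lesssim\|R^{1/2}g\|$,
both $T_j$ and $H_jP^\perp$ are left multiples of $R^{1/2}P^\perp$ by bounded
operators. In view of \eqref{doEq2}, it suffices to prove that
$s_n(P^\perp R^{1/2})=O(n^{-1/(2\kappa)})$.

Fix $q\ge0$. Consider those $\phi\in S$ for which $g=R^{1/2}\phi$ vanishes to
order $2(q-l)$ at every $a\in X_l$, for all $l\le q$. They form a closed
subspace of codimension
$$
\lesssim\sum_{l\le q}2^{l\kappa}(q-l+1)^d\lesssim2^{q\kappa}.
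$$
For $a\in X_l$, the Schwarz lemma on $a+\frac13D_a$ and the mean value
inequality give
$$
v(a)\sup_{a+\frac14D_a}|g|^2\lesssim
(3/4)^{4(q-l)_+}\int_{a+\frac12D_a}|g|^2 .
$$
On $\supp\chi_a$, the function $(g^\sharp)^2$ is bounded by the supremum on
the left. Summing, and using Corollary \ref{ifCor1} and Proposition
\ref{svProp2}, we find
$$
\|P^\perp g\|^2\lesssim\|1_Wg^\sharp\|^2\lesssim
\sum_{l\ge0}(3/4)^{4(q-l)_+}2^{-l}\|\phi\|^2\lesssim2^{-q}\|\phi\|^2,
$$
because $(3/4)^4<1/2$. The minimax principle completes the proof.
\end{proof}

\section{A Linear Quotient that is not Essentially Normal}\label{S:fa}

We now alter the inner product of $H^2$ by a form of rank one in each degree.
The alteration is too slow to disturb the essential normality of the module,
but a quotient detects it abruptly.

\begin{thm}\label{faThm1}
For every $d\ge2$ there is a graded completion $G$ that is $p$-essentially
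normal for all $p>d$, and whose quotient by the submodule generated by
$z_1,\dots,z_{d-1}$ is not essentially normal.
\end{thm}

\begin{proof}
Let $\A_n$ be the space of homogeneous polynomials of degree $n$. For a unit
vector $u\in\C^d$, evaluation at $u$ on $\A_n\subseteq H^2$ is represented by
the unit vector $\langle z,u\rangle^n$. Given numbers $c_n\ge1$ and unit
vectors $u_n$, define a graded inner product by
\begin{equation}\label{faEq1}
\|f\|^2=\|f\|^2_{H^2}+(c_n^2-1)|f(u_n)|^2,\qquad f\in\A_n .
\end{equation}
Choose a smooth $\varphi\ge0$ with compact support in $(0,1)$, such that
$\varphi(1/2)>0$ and $\varphi'(1/2)=\log2$. Put
$$
\log c_n=\sum_{b\ge1}4^b\varphi(4^{-b}n-1),\qquad t_n=c_{n+1}/c_n .
$$
The $t_n$ are bounded above and away from zero, and $t_{n+1}-t_n=O(1/n)$.

Consider first the completion $G^0$ obtained by taking every $u_n$ equal to
$e=(0,\dots,0,1)$. Identify $G^0$ with $H^2$ by the unitary that multiplies
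$z_d^n$ by $c_n$ and fixes all other monomials. Its coordinate operators
$Z^0_j$ then agree with the $d$-shift $S_j$ on those other monomials, while
$$
Z^0_dz_d^n=t_nz_d^{n+1},\qquad Z^0_jz_d^n=c_n^{-1}z_jz_d^n\quad(j<d).
$$
Write $H^2=H'\oplus H''$, where $H'$ is spanned by the powers of $z_d$. For
$j<d$ we have $\|z_jz_d^n\|_{H^2}=(n+1)^{-1/2}$. So the off-diagonal corners
of $Z^0_j$ and $S_j$ lie in $\mathcal L^p$ for $p>2$. Their blocks on $H''$
coincide. On $H'$ the blocks vanish for $j<d$, and for $j=d$ they are weighted
shifts with weights $t_n$ and $1$. Therefore
$$
[Z_j^{0*},Z^0_k]-[S_j^*,S_k]\in\mathcal L^p,\qquad p>2 .
$$
Since $H^2$ is $p$-essentially normal for $p>d$ \cite{arvIII}, so is $G^0$.
Moreover $\sum Z^0_jZ_j^{0*}$ is a compact perturbation of
$\operatorname{diag}(t_{n-1}^2)\oplus\mathbf1$, and so is Fredholm.

Now let $u_n$ be constant on each block $4^b\le n<4^{b+1}$, and let $G$ be the
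resulting completion. We have $c_n=1$ for $n\le4$ and for
$2\cdot4^b\le n\le4^{b+1}$. So in any three consecutive degrees,
\eqref{faEq1} is given by a single vector $u$. A unitary change of variables
carries these three summands isometrically onto those of $G^0$, and replaces
the $Z_j$ by unitary combinations of the $Z^0_k$. It follows that the $Z_j$
are bounded, that $\sum Z_jZ_j^*$ is Fredholm, and that
$$
\sum_{j,k}\big\|[Z_j^*,Z_k]|_{\A_n}\big\|_{\mathcal L^p}^p\lesssim
\sum_{j,k}\big\|[Z_j^{0*},Z^0_k]|_{\A_n}\big\|_{\mathcal L^p}^p
$$
uniformly in $n$. Thus $G$ is a graded completion, $p$-essentially normal for
$p>d$, whatever vectors are chosen on the blocks.

In degree $n$, the submodule generated by $z_1,\dots,z_{d-1}$ is the kernel of
evaluation at $e$. The squared norm of that functional on $\A_n\subseteq G$ is
$$
\lambda_n=1-a_n+a_nc_n^{-2},\qquad a_n=|\langle e,u_n\rangle|^{2n}.
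$$
So the class of $z_d^n$ in the quotient has norm $\lambda_n^{-1/2}$, and $B_d$
is a weighted shift with squared weights $\lambda_n/\lambda_{n+1}$.

Let $n=\frac32\cdot4^b$, and choose the vector on the $b$th block so that
$1-a_n=c_n^{-2}$. As $b\to\infty$ we have $c_n\to\infty$ and
$t_{n-1},t_n\to2$. Since $a_{n\pm1}=a_n^{1\pm1/n}$, also
$c_n^2(1-a_{n\pm1})\to1$. Hence
$$
c_n^2\lambda_{n-1}\to5,\qquad c_n^2\lambda_n\to2,\qquad
c_n^2\lambda_{n+1}\to\tfrac54 .
$$
The eigenvalue of $[B_d^*,B_d]$ in degree $n$ is
$\lambda_n/\lambda_{n+1}-\lambda_{n-1}/\lambda_n$, which tends to
$\frac85-\frac52\ne0$. So this commutator is not compact.
\end{proof}

The quotient is one of the linearized quotients of Problem B, with $E=\C$ and
with $\C e$ as the defining subspace of $d\cdot E$.

\section{Concluding Remarks, Open Problems}\label{S:cp}

Several special cases preceded the solution on the ball, among them the graded
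principal ideals of Guo and Wang \cite{GW}, the principal ideals of Douglas
and Wang \cite{DW}, and the smooth cones of Engli\v s and Eschmeier \cite{EE}.
The idea that bounds for polynomial division control commutators is due to
Shalit \cite{Sha}, and Y.~Wang \cite{Wang} developed a local version of it.
Theorem \ref{ifThm1} belongs to that line of thought.

Away from the ball, Douglas, Guo and Wang \cite{DGW} treated principal
submodules on strongly pseudoconvex domains, with exponent $p>d$. Ding
\cite{Ding} treated varieties satisfying smoothness and transversality
conditions at the boundary, and Jabbari and Tang \cite{JT} treated monomial
ideals on ellipsoids. The papers \cite{DGW,Ding} allow holomorphic data that
are not polynomial, which we do not. Nor do our integral norms reach ungraded
submodules of $H^2$, which are covered by \cite{DFT2}. We leave three
questions.

\vskip0.1in
{\bf Problem 1.} Does (A3) hold with $w=1$ on every bounded convex domain?
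Since (A1) and (A2) always hold there, this would give \eqref{inEq1} for the
unweighted Bergman module of every such domain.

\vskip0.1in
{\bf Problem 2.} Does \eqref{inEq1} persist for submodules generated by
finitely many functions holomorphic near $\overline\Omega$?

\vskip0.1in
{\bf Problem 3.} Does the endpoint estimate of Theorem \ref{svThm1} hold for
ungraded submodules of $H^2\otimes E$?

\appendix
\section{Examples of Admissible Domains}\label{S:ex}

Here we prove Theorem \ref{adThm1}. By Schur's test, (A3) holds if there is a
positive function $\phi$ with
\begin{equation}\label{exEq1}
K_N\phi\lesssim\phi,\qquad
\int_\Omega\nu(z,\zeta)^{-N}\phi(z)w(z)\,dz\lesssim
v(\zeta)\phi(\zeta)w(\zeta).
\end{equation}
For $w=\delta^s$ we use the following criterion, in which $\lambda\ge2$ and
$\tau>0$.

\begin{prop}\label{exProp1}
Suppose that $\delta(z)\lesssim\nu^2\delta(\zeta)$, and that for each
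$t\in(-1,0)$
\begin{align}
\int_{\{z\in\Omega:\ \nu\le\lambda\}}\delta(z)^t\,dz
&\lesssim\lambda^Cv(\zeta)\delta(\zeta)^t,\label{exEq2}\\
\int_{\{\zeta\in\Omega:\ \nu\le\lambda,\ \tau/2<\delta(\zeta)\le\tau\}}
\frac{d\zeta}{v(\zeta)}&\lesssim\lambda^C.\label{exEq3}
\end{align}
Then (A3) holds for $w=\delta^s$, $s>-1$.
\end{prop}

\begin{proof}
Take $-1<t<\min(0,s)$ and $\phi=\delta^{t-s}$. Summing \eqref{exEq2} over
dyadic $\lambda$ gives the second inequality of \eqref{exEq1} for large $N$.
By \eqref{exEq3}, $K_N\phi(z)$ is bounded by a multiple of
$\sum\lambda^{C-N}\tau^{t-s}$, summed over dyadic $\lambda$ and dyadic
$\tau\gtrsim\lambda^{-2}\delta(z)$. For large $N$ this is $\lesssim\phi(z)$.
\end{proof}

\begin{proof}[Conditions (A1) and (A2) for convex domains]
By convexity, $\zeta\mapsto D_\zeta$ is concave with respect to Minkowski
sums. For $z\ne\zeta$ in $\Omega$ we can write
$\zeta=\nu^{-1}z+(1-\nu^{-1})z'$ with $z'\in\overline\Omega$. Hence
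$$
D_z\subseteq\nu D_\zeta,\qquad\text{and}\qquad
(1-|z-\zeta|_\zeta)D_\zeta\subseteq D_z\quad\text{if }|z-\zeta|_\zeta<1 .
$$
Since $\delta(\zeta)$ is the inradius of $D_\zeta$, this gives (A1) for both
kinds of weight, and also $\delta(z)\le\nu\delta(\zeta)$.

For (A2) we use supporting half-spaces, as in Frankel \cite{Fra}. Fix
$a\in\Omega$. Let $\Pi$ be the compact set of complex linear functionals $q$
with $\re q(z-a)\ge-1$ on $\Omega$. By separation,
$|y|_a=\max_{q\in\Pi}|q(y)|$. Choose $q_1,\dots,q_d\in\Pi$ with determinant of
maximal modulus. Cramer's rule gives $|y|_a\le\sum_j|q_j(y)|$. So the function
$$
k_a(z)=\prod_{j=1}^d\big(2+q_j(z-a)\big)^{-1}
$$
satisfies $|k_a(z)|\lesssim\nu(z,a)^{-1}$ and $|\partial k_a(z)|_a\lesssim1$
on $\Omega$, while $|k_a|\ge3^{-d}$ on $a+D_a$. With a partition of unity from
Remark \ref{adRem1}, put
$$
Q=\sum_{a\in X}\frac{\chi_a(\zeta)}{k_a(\zeta)}\sum_j
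\Big(\int_0^1\frac{\partial k_a}{\partial z_j}(z+t(\zeta-z))\,dt\Big)d\zeta_j .
$$
Then $\gamma=\sum_a\chi_a(\zeta)k_a(z)/k_a(\zeta)$, so
$|\gamma|\lesssim\nu^{-1}$. The operator $\dbar$ falls only on the $\chi_a$,
so $|\dbar Q|_\zeta\lesssim1$.
\end{proof}

\begin{proof}[Condition (A3) in case (c)]
Take $\phi=v^{-s}$. The second inequality of \eqref{exEq1} is clear for
$N>2d$. The balanced convex set $\nu D_\zeta$ contains both $D_z$ and
$z-\zeta$. Therefore
$$
\nu^{2d}v(\zeta)\gtrsim v(z)(1+|z-\zeta|_z)^2 .
$$
For $N\ge2d(1+s)$ it follows that
$$
K_N\phi(z)\lesssim v(z)^{-1-s}\int_{\C^d}(1+|y|_z)^{-2-2s}\,dy\lesssim\phi(z),
$$
since $2+2s>2d$.
\end{proof}

\begin{proof}[Condition (A3) in case (b)]
The set $T$ in \eqref{exEq2} is convex, contains $\zeta$, and has volume at
most $\lambda^{2d}v(\zeta)$. Since $\delta$ is concave,
$\delta(\zeta+r(x-\zeta))\ge(1-r)\delta(\zeta)$ for $x\in\partial T$ and
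$0\le r\le1$. Integration in polar coordinates gives \eqref{exEq2}.

Let $\rho$ be the signed distance to $\partial\Omega$, a convex function that
is negative on $\Omega$. Let $\zeta,\zeta'$ belong to the set in
\eqref{exEq3}, and let $y\in D_{\zeta'}$. Then
$z+\lambda y\in\zeta'+2\lambda D_{\zeta'}$, so tameness gives
$\rho(z+\lambda y)\lesssim\lambda^C\tau$. Write
$\zeta=\lambda^{-1}z+(1-\lambda^{-1})z'$ with $z'\in\overline\Omega$.
Convexity gives $\rho(\zeta+y)\lesssim\lambda^C\tau$. As
$\rho(\zeta)<-\tau/2$, convexity again gives $\rho(\zeta+\eta y)<0$, where
$\eta$ is a small multiple of $\lambda^{-C}$. Thus
$\eta D_{\zeta'}\subseteq D_\zeta$, and the same holds with $\zeta,\zeta'$
interchanged. So the set in \eqref{exEq3} lies in
$z+\lambda\eta^{-1}D_\zeta$, and $v\ge\eta^{2d}v(\zeta)$ on it. This proves
\eqref{exEq3}.
\end{proof}

\begin{proof}[Tameness of the examples]
Suppose that $\Omega$ is smooth and convex, and that complex lines have order
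of contact at most $k$ with the boundary. Only points $\zeta$ near the
boundary matter, and there the signed distance $\rho$ is smooth. For a unit
vector $e$, put
$$
\omega(r)=\sup\{|\rho(\zeta+te)-\rho(\zeta)|:t\in\C,\ |t|\le r\}.
$$
By compactness, the Taylor polynomial of degree $k$ of
$\rho(\zeta+te)-\rho(\zeta)$ has a coefficient bounded away from zero. So for
$r$ below a fixed $r_0$, $\omega(r)$ is comparable to the supremum of that
polynomial on $|t|\le r$. Hence $\omega(r)\gtrsim r^k$ for $r\le r_0$, and
$\omega(\lambda r)\lesssim\lambda^k\omega(r)$ for $\lambda r\le r_0$. If
$re\in D_\zeta$, convexity gives $\omega(r)\le\delta(\zeta)$. This proves
\eqref{adEq1} when $\lambda r\le r_0$. Otherwise
$\lambda r\lesssim(\lambda r)^k\lesssim\lambda^k\delta(\zeta)$, and
\eqref{adEq1} follows again.

For an ellipsoid take $\rho=\sum|z_j|^{q_j}-1$. Then $|\rho|\asymp\delta$
inside $\Omega$, and $\dist(\cdot,\Omega)\lesssim\rho$ outside. For $q\ge1$
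and $x,y\in\C$, subtract from $|x+y|^q$ its Taylor polynomial of degree one in
$y$, taken to be $0$ when $x=0$. The remainder is nonnegative and is
$\lesssim|y|^2(|x|+|y|)^{q-2}$. Its mean over the rotations of $y$ is
comparable to that quantity, as one sees from Taylor's formula for small
$|y|/|x|$, and from homogeneity and compactness otherwise. So for
$y\in D_\zeta$, both the linear part of $\rho(\zeta+y)-\rho(\zeta)$ and
$\sum_j|y_j|^2(|\zeta_j|+|y_j|)^{q_j-2}$ are $O(\delta(\zeta))$. Both grow at
most polynomially when $y$ is dilated, and \eqref{adEq1} follows.
\end{proof}

\begin{proof}[Case (a)]
By Forn\ae ss' theorem \cite{For}, $\Omega$ has a defining function
$\rho=\sigma\circ\psi$, where $\psi$ is a holomorphic embedding of a
pseudoconvex neighborhood of $\overline\Omega$ into some $\C^n$, and $\sigma$
is smooth with positive definite real Hessian on a convex set containing
$\psi(\overline\Omega)$. Write $\delta=-\rho$ and, with a small constant $c$,
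put
\begin{equation}\label{exEq4}
c^2|y|_\zeta^2=\frac{|y|^2}{\delta(\zeta)}
+\frac{|\partial\rho_\zeta(y)|^2}{\delta(\zeta)^2}.
\end{equation}
Taylor's formula gives (A1), and $v\asymp\delta^{d+1}$.

By Hefer's lemma,
$\psi_l(\zeta)-\psi_l(z)=\sum_j\psi_{lj}(\zeta,z)(\zeta_j-z_j)$ with
$\psi_{lj}$ holomorphic. As in the Henkin--Ram\'\i rez construction, set
$$
H=\sum_{l,j}(\partial_l\sigma)(\psi(\zeta))\,\psi_{lj}(\zeta,z)\,d\zeta_j,
\qquad\Phi=\delta(\zeta)+\iota H,\qquad Q=H/\Phi .
$$
Then $H=\partial\rho+O(|z-\zeta|)$ and $\gamma=\delta(\zeta)/\Phi$. Convexity
of $\sigma$ gives $\re\Phi\gtrsim\delta(\zeta)+|z-\zeta|^2$. Hence
$$
|\Phi|\gtrsim\delta(\zeta)+|z-\zeta|^2+|\partial\rho_\zeta(z-\zeta)|
\gtrsim\nu\,\delta(\zeta),
$$
and $|\gamma|\lesssim\nu^{-1}$. Vectors in $D_\zeta$ have length
$\lesssim\delta(\zeta)^{1/2}$. It follows that
$|\dbar H|_\zeta\lesssim\delta(\zeta)$ and
$|H|_\zeta+|\dbar\Phi|_\zeta\lesssim\nu\,\delta(\zeta)$. Since
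$\dbar Q=\Phi^{-1}\dbar H-\Phi^{-2}\dbar\Phi\wedge H$, condition (A2) holds.
As $H$ and $\Phi$ are smooth on $\overline\Omega\times\overline\Omega$, the
same formulas give
\begin{equation}\label{exEq5}
|\partial_z\gamma|\lesssim\nu^{-1}\delta(\zeta)^{-1},\qquad
|\partial_z\dbar Q|_\zeta\lesssim\nu^2\delta(\zeta)^{-1}.
\end{equation}

Finally, $\nu\le\lambda$ implies
$$
|z-\zeta|^2+\delta(z)+|\partial\rho_\zeta(z-\zeta)|+|\partial\rho_z(z-\zeta)|
\lesssim\lambda^2\delta(\zeta).
$$
If $\lambda^2\delta(\zeta)$ is bounded below, \eqref{exEq2} and \eqref{exEq3}
are trivial. Otherwise $z$ and $\zeta$ are close to each other and to the
boundary. Then \eqref{exEq2} follows on using $\rho(z)$,
$\operatorname{Im}\partial\rho_\zeta(z-\zeta)$ and $2d-2$ tangential variables
as coordinates. The set in \eqref{exEq3} has volume
$\lesssim(\lambda^2\tau)^{d+1}$, which proves \eqref{exEq3}. Proposition
\ref{exProp1} now gives (A3).
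\end{proof}

\end{document}
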